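\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\numberwithin{equation}{section}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\PSH}{{\mathcal{PSH}}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\bom}{{\overline\Omega}}
\newcommand{\pom}{{\partial\Omega}}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}

\allowdisplaybreaks
\title[Beyond the Moser-Trudinger threshold]{Blow-up and existence beyond the Moser-Trudinger threshold for the complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

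\begin{document}

\begin{abstract}
We prove that the complex Monge-Amp\`ere mean field equation on a strictly pseudo-convex domain with nontrivial homology is solvable for every mass that is not a multiple of $(n+1)^n$. In particular, such a domain carries K\"ahler-Einstein metrics with Einstein constant $1$ and arbitrarily large volume. The proof rests on a blow-up analysis, which we derive from a reverse Moser-Trudinger inequality satisfied by all solutions.
\end{abstract}

\maketitle

\baselineskip=16.4pt
\parskip=3pt

\section{Introduction}

A principal use of the Moser-Trudinger inequality \cite{M} is the study of the mean field equation
$$-\Delta w=\varrho\,\frac{e^w}{\int_\Om e^w\,dx}\ \ \text{in }\Om\subset\R^2,\qquad w=0\ \ \text{on }\pom .$$
The inequality yields a solution for $\varrho<8\pi$. Larger values of $\varrho$ require two further results. First, solutions can blow up only at finitely many interior points, each of which carries mass $8\pi$ \cite{BM,NS,LS,MW}. Second, if $\Om$ is not simply connected, there is a solution for every $\varrho\notin 8\pi\mathbb N$ \cite{DJLW,CLin}. In this paper we study both questions for the complex Monge-Amp\`ere operator.

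Let $\Om\subset\C^n$ be a bounded, strictly pseudo-convex domain with smooth boundary. Let $dm=V\,dx$ be a probability measure on $\Om$, where $V\in C^\infty(\bom)$ is positive and $dx$ is the Lebesgue measure. We normalize $dd^c=\frac{\sqrt{-1}}{2\pi}\p\bar\p$, so that $(dd^c\log|z|^2)^n=\delta_0$. For $\La>0$, consider
\beq\label{MF}
\begin{cases}
(dd^cu)^n=\La\,\dfrac{e^{-u}\,dm}{\int_\Om e^{-u}\,dm}& \text{in }\Om,\\[6pt]
u=0&\text{on }\pom .
\end{cases}
\eeq
By a solution we mean a pluri-subharmonic function $u\in C(\bom)$ satisfying \eqref{MF}. It is automatically smooth on $\bom$ (Lemma \ref{smooth}). Denote
$$\cE(u)=\frac1{n+1}\int_\Om(-u)(dd^cu)^n,\qquad Z(u)=\int_\Om e^{-u}\,dm .$$
Then \eqref{MF} is the Euler equation of
$$J_\La(u)=\frac{\cE(u)}{\La}-\log Z(u).$$
The role of $8\pi$ is played by
$$\La_n=(n+1)^n .$$
The functional $J_\La$ is bounded below for $\La<\La_n$ and unbounded below for $\La>\La_n$. Our main result is the following.

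\begin{theo}\label{exist}
Suppose that $H_d(\Om;\mathbb Z)\ne0$ for some $d\ge1$. Then \eqref{MF} has a solution $u\in C^\infty(\bom)$ for every $\La>0$ that is not an integer multiple of $(n+1)^n$.
\end{theo}

When $V$ is constant, $\omega=\sqrt{-1}\p\bar\p u$ satisfies $\mathrm{Ric}(\omega)=\omega$ and $\int_\Om\omega^n=(2\pi)^n\La$. So every such domain has K\"ahler-Einstein fillings, in the sense of \cite{GKY}, of every volume outside a discrete set. By contrast, compact K\"ahler-Einstein manifolds with $\mathrm{Ric}(\omega)=\omega$ have volume at most $(2\pi)^n\La_n$ \cite{F}. The topological hypothesis cannot be dropped: on the ball with constant $V$ there is no solution for $\La\ge\La_n$ \cite{Li}.

Theorem \ref{exist} depends on the next result, which holds without any topological assumption. For a finite set $S\subset\Om$, let $G_S$ be the pluri-complex Green function with poles in $S$. It is the largest negative pluri-subharmonic function bounded above by $\log|z-a|^2+O(1)$ near each $a\in S$.

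\begin{theo}\label{blow}
Let $u_j$ be solutions of \eqref{MF} with masses $\La^{(j)}\to\La\in(0,\infty)$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item[(i)] $u_j$ converges uniformly on $\bom$ to a solution with mass $\La$.
\item[(ii)] There is a nonempty finite set $S$ in the interior of $\Om$ such that $u_j$ is locally uniformly bounded on $\bom\setminus S$, and
$$(dd^cu_j)^n\rightharpoonup\sum_{a\in S}M_a\delta_a,\qquad M_a\ge(n+1)^n .$$
\end{enumerate}
In case {\rm(ii)}, suppose either that $J_{\La^{(j)}}(u_j)$ is bounded below or that $\La=\La_n$. Then $M_a=(n+1)^n$ for every $a\in S$, and $u_j\to(n+1)G_S$ in $L^1(\Om)$.
\end{theo}

The Moser-Trudinger inequality for the complex Monge-Amp\`ere energy was proved by Berman and Berndtsson \cite{BB}, with a coefficient arbitrarily close to the optimal one. A proof by PDE methods, with a smaller exponential coefficient, was given by Wang, Wang and Zhou \cite{WWZ}. Equation \eqref{MF} was solved for $\La<\La_n$ in \cite{BB}; see also \cite{GKY,Ce2}. Recently Chen and Ma \cite{CM} and Deng, Wang, Wang and Zhou \cite{DWWZ} classified the solutions on the ball for constant $V$, and the inequality with the critical coefficient was obtained in \cite{DWWZ}. In all these works the solutions have mass below $\La_n$. For $n\ge2$ and $\La>\La_n$, we know of no earlier existence theorem on domains without symmetry.

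Blow-up was studied in \cite{BB} for minimizers of $J_\La$ as $\La\uparrow\La_n$, under the assumption that it does not occur at the boundary. It was conjectured there that the limit is $n+1$ times a Green function. Theorem \ref{blow} removes the assumption and proves the conjecture, for arbitrary solutions. It also gives a uniform bound for all solutions with $\La\le\La_n-\eps$. The Brezis-Merle type inequalities of \cite{ACKPZ,BB} give such a bound only below $n^n$.

The two dimensional blow-up analysis relies on the classification of entire solutions and on local elliptic estimates. Neither is available here. For instance, $2\sum_i\log(1+|z_i|^2)$ solves $(dd^cu)^n=ce^{-u}dx$ on $\C^n$ with mass $2^nn!$, which is less than $\La_n$ when $n\ge2$. Our argument involves no rescaling. Instead we show that solutions satisfy the Moser-Trudinger inequality in the opposite direction (Theorem \ref{reverse}). The proof applies Berndtsson's convexity theorem along a geodesic, as was done in \cite{BB} for functions with circular symmetry. The new point is the linear functional to which the theorem is applied, namely integration against the Monge-Amp\`ere measure of the solution itself. With this choice no symmetry is needed.

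The paper is organized as follows. In Section 2 we prove an improved and a reverse Moser-Trudinger inequality. In Section 3 we prove Theorem \ref{blow}, in five steps. In Section 4 we deduce Theorem \ref{exist} by a min-max argument in the space of probability densities.

\section{Moser-Trudinger type inequalities}

In this section we prove the two inequalities on which the paper is based. We begin with the known results that will be used.

Fix a defining function $\rho$ of $\Om$ that is smooth and strictly pluri-subharmonic near $\bom$, and a ball $B\supset\bom$. For a bounded hyper-convex domain $D$, let $\PSH_0(D)$ be the set of bounded pluri-subharmonic functions that tend to $0$ at $\p D$ and have finite Monge-Amp\`ere mass. Cegrell's class $\mathcal F(D)$ consists of the decreasing limits of such functions with uniformly bounded mass \cite{Ce1}. We write $\cE_D$ for the energy on $D$. It is convex, which means that
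\beq\label{convex}
\int_D(-w)(dd^cu)^n\le\cE_D(w)+n\cE_D(u),\qquad u,w\in\PSH_0(D).
\eeq

For $0\le f\in L^2(\Om)$ there is a unique $\varphi_f\in\PSH_0(\Om)\cap C(\bom)$ with $(dd^c\varphi_f)^n=f\,dm$, and $\|\varphi_f\|_{L^\infty}\le C\|f\|_{L^2}^{1/n}$ \cite{CP}. If $\nu=f\,dm$ we also write $\varphi_\nu$. The Brezis-Merle type inequality states that $\int_\Om e^{-\alpha u}dx\le C$, for some $\alpha>0$, whenever $u\in\PSH_0(\Om)$ has mass at most $1$ \cite{ACKPZ,WWZ}. By the comparison principle $|\varphi_f-\varphi_g|\le-\varphi_{|f-g|}$. Hence
\beq\label{stab}
\|\varphi_f-\varphi_g\|_{L^\infty}\le C\|f-g\|_{L^2}^{1/n},\qquad
\|\varphi_f-\varphi_g\|_{L^1}\le C\|f-g\|_{L^1}^{1/n}.
\eeq
By \cite[Theorem 1.5]{BB}, for every $0<b<n+1$,
\beq\label{MT}
\log Z(u)\le b^{-n}\cE(u)+C_b .
\eeq
This is stated there for smooth functions. It extends to all $u=\varphi_f$ by \eqref{stab} and \cite{CKNS}.

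For a probability density $f$, write $\Ent(f)=\int f\log f\,dm\ge0$. If $f$ vanishes outside a set $F$, Jensen's inequality gives
\beq\label{jensen}
\int \phi f\,dm\le\Ent(f)+\log\int_Fe^\phi\,dm .
\eeq

For a pluri-subharmonic function $w$, let $c_a(w)$ be the supremum of those $c$ for which $e^{-cw}$ is integrable near $a$. For $w\in\mathcal F(D)$, let $e_i(w,a)$ be the mass of $(dd^cw)^i\wedge(dd^c\log|z-a|^2)^{n-i}$ at $a$. Thus $e_0=1$ and $e_1$ is the Lelong number. We use two theorems on these quantities.
\begin{itemize}
\item (Demailly-Koll\'ar \cite{DK}.) If pluri-subharmonic functions $w_j$ converge to $w$ in $L^1_{loc}$ and $c<c_a(w)$, then $\int_Ue^{-cw_j}dx$ is bounded for large $j$, for some neighborhood $U$ of $a$.
\item (Demailly-Pham \cite{DP}.) If $w\in\mathcal F(D)$, then either $e_1=0$ and $c_a(w)=\infty$, or all $e_i$ are positive and
\beq\label{DP}
c_a(w)\ge\sum_{i=0}^{n-1}\frac{e_i}{e_{i+1}}\ge n\,e_n^{-1/n}.
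\eeq
\end{itemize}

The following lemma is proved in \cite{DWWZ} for the ball, and we follow that argument.

\begin{lem}\label{smooth}
Every solution of \eqref{MF} belongs to $C^\infty(\bom)$.
\end{lem}

\begin{proof}
Let $\lambda=\La/Z(u)$. Since $A\rho\le u\le0$ for large $A$, extending $u$ by $A\rho$ gives a continuous pluri-subharmonic function near $\bom$. For such initial data, Do's theorem \cite[Theorem 0.1]{Do} provides a solution $U\in C^\infty((0,\frac12)\times\bom)\cap C([0,\frac12)\times\bom)$ of
$$(dd^cU)^n=\lambda(1-t)^ne^{\p_tU}dm,\qquad U(0,\cdot)=u,\qquad U|_{\pom}=0,$$
which is strictly pluri-subharmonic for $t>0$. The function $W=(1-t)u$ solves the same problem.

Suppose that $W-U-\eps t$ has a positive maximum on $[0,\frac14]\times\bom$, at $(t_0,z_0)$. Then $t_0>0$, $z_0\in\Om$, and $\p_tW>\p_tU$ at this point. So at time $t_0$, on a small ball centered at $z_0$, we have $(dd^cW)^n\ge(dd^c(U+\eta|z-z_0|^2))^n$ for some $\eta>0$. By the comparison principle, $W-U-\eta|z-z_0|^2$ attains its maximum on the boundary of that ball, a contradiction. Thus $W\le U$. The same argument with $U-\eta|z-z_0|^2$ gives $U\le W$. Hence $u=\frac43U(\frac14,\cdot)$.
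\end{proof}

\begin{lem}\label{limit}
Let $D$ be $\Om$ or $B$. Let $w_j\in\PSH_0(D)$, and suppose that $(dd^cw_j)^n\rightharpoonup\mu$ as measures on $\overline D$. Then a subsequence converges in $L^1(D)$ to some $w\in\mathcal F(D)$, and
$$\int_D(dd^cw)^n\le\mu(\overline D),\qquad e_n(w,a)\le\mu(\{a\})\quad\forall\,a\in D .$$
If $\mu(\{a\})<(n/p)^n$, then along this subsequence $e^{-pw_j}$ is bounded in $L^1$ near $a$.
\end{lem}

\begin{proof}
The Brezis-Merle type inequality gives a subsequence converging in $L^1$ to a pluri-subharmonic function $w$. The functions $\tilde w_j=(\sup_{i\ge j}w_i)^*\ge w_j$ belong to $\PSH_0(D)$, have mass at most that of $w_j$, and decrease to $w$. This proves $w\in\mathcal F(D)$ and the first inequality.

For $\chi\in\PSH_0(D)\cap C(\overline D)$, integration by parts gives $\int(-\chi)(dd^c\tilde w_j)^n\le\int(-\chi)(dd^cw_j)^n$. Therefore $\int(-\chi)(dd^cw)^n\le\int(-\chi)\,d\mu$. Take $\chi=\max(G/\tau,-1)$, where $G$ is the Green function of $D$ with pole $a$, and let $\tau\to\infty$. This gives the second inequality. The last assertion follows from \eqref{DP} and the Demailly-Koll\'ar theorem.
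\end{proof}

To apply Lemma \ref{limit} at points of $\pom$, we extend a measure $\nu$ on $\Om$ by zero and solve the Dirichlet problem in $B$. By the comparison principle, the solution $\tilde\varphi_\nu\in\PSH_0(B)$ satisfies $\tilde\varphi_\nu\le\varphi_\nu$ in $\Om$.

\begin{lem}\label{far}
Given $p,r>0$, there is a constant $C$ such that $\int_Fe^{-p\varphi_\nu}dm\le C$ whenever $\nu$ is a probability measure with bounded density and $F\subset\bom$ is at distance at least $r$ from its support.
\end{lem}

\begin{proof}
Otherwise there are such measures $\nu_j$ and points $x_j\to x$ in $\bom$ with $\nu_j(B_r(x_j))=0$ and $\int_{\Om\cap B_{r/4}(x_j)}e^{-p\varphi_{\nu_j}}dm\to\infty$. Any weak limit of $\nu_j$ vanishes on $B_r(x)$. Applying Lemma \ref{limit} to $\tilde\varphi_{\nu_j}$ at the points of the compact set $\bom\cap\overline B_{r/2}(x)$, we get a contradiction.
\end{proof}

The coefficient in \eqref{MT} improves when $e^{-u}$ is spread over several regions. In two dimensions this was proved by Chen and Li \cite{CLi} using cut-off functions. Since these destroy pluri-subharmonicity, we decompose the measure instead.

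\begin{theo}\label{improved}
Let $k\ge0$ be an integer, $0<b<n+1$ and $r,\gamma>0$. Let $u\in\PSH_0(\Om)$. Suppose that there are closed sets $F_0,\dots,F_k\subset\bom$, at mutual distance at least $r$, such that $\int_{F_i}e^{-u}dm\ge\gamma Z(u)$ for all $i$. Then
$$\log Z(u)\le\frac{\cE(u)}{(k+1)\,b^n}+C,$$
where $C$ is independent of $u$ and of the sets $F_i$.
\end{theo}

\begin{proof}
Denote $Z_i=\int_{F_i}e^{-u}dm$, $\nu_i=Z_i^{-1}1_{F_i}e^{-u}dm$ and $\varphi_i=\varphi_{\nu_i}$. Let $h_i$ be the entropy of the density of $\nu_i$, so that
\beq\label{hi}
\int(-u)\,d\nu_i=h_i+\log Z_i .
\eeq
Choose $b'\in(b,n+1)$ and $p>0$ with $\frac b{b'}+\frac{kb}p\le1$. By \eqref{jensen} and \eqref{MT},
$$(n+1)b'\cE(\varphi_i)=\int(-b'\varphi_i)\,d\nu_i\le h_i+b'\cE(\varphi_i)+C .$$
Hence $n\cE(\varphi_i)\le h_i/b'+C$. For $l\ne i$, \eqref{jensen} and Lemma \ref{far} give $\int(-\varphi_l)\,d\nu_i\le h_i/p+C$.

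Let $\nu=b^n\sum_i\nu_i$. By the comparison principle $\varphi_\nu\ge b\sum_i\varphi_i$. Therefore
$$n\cE(\varphi_\nu)\le b^{n+1}\sum_i\Big(n\cE(\varphi_i)+\sum_{l\ne i}\int(-\varphi_l)\,d\nu_i\Big)\le b^n\sum_ih_i+C .$$
By \eqref{convex} and \eqref{hi},
$$\cE(u)\ge\int(-u)\,d\nu-n\cE(\varphi_\nu)\ge b^n\sum_i\log Z_i-C\ge(k+1)b^n\log Z(u)-C.\qedhere$$
\end{proof}

We turn to the reverse inequality. It uses two more known results, valid on any bounded hyper-convex domain $D$.

First, any $u,v\in\PSH_0(D)$ are joined by a geodesic $u_t\in\PSH_0(D)$, $0\le t\le1$, with $u_0=u$ and $u_1=v$ \cite{BB,R2}. The function $(\zeta,z)\mapsto u_{\mathrm{Re}\,\zeta}(z)$ is pluri-subharmonic, $|u_t-u|\le Ct$, $|u_t-v|\le C(1-t)$, and
\beq\label{affine}
\cE_D(u_t)=(1-t)\cE_D(u)+t\cE_D(v).
\eeq

Second, let $\psi$ be a bounded pluri-subharmonic function on $D$. Equip the space of square integrable holomorphic functions on $D$ with the norms $\|f\|_t^2=\int_D|f|^2e^{-u_t-\psi}dx$. Let $\xi(f)=\int_Df\theta\,dx$, where $\theta\in L^\infty(D)$. By Berndtsson's theorem \cite{B1,B2}, the dual norm $\|\xi\|_t$ is a log-convex function of $t$; see also \cite{BLe} for its use with a general linear functional. It is enough to know this for compactly supported $\theta$, since cutting off $\theta$ near $\p D$ changes $\|\xi\|_t$ by a uniformly small amount.

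For a probability measure $\nu$ on $D$ and $v\in\PSH_0(D)$, denote
$$N(\nu,v)=\sup\Big\{\Big(\int_D|f|\,d\nu\Big)^2\ \Big|\ f\in\mathcal O(D),\ \int_D|f|^2e^{-v}dx\le1\Big\}.$$

\begin{theo}\label{reverse}
Let $D\subset\Om$ be a hyper-convex domain. Suppose that $u\in\PSH_0(D)$ satisfies
$$(dd^cu)^n=M\nu,\qquad \nu=\frac{e^{-u}\,dm}{\int_De^{-u}\,dm},$$
for some $M>0$. Then for every $v\in\PSH_0(D)$,
\beq\label{rev}
\frac{\cE_D(u)}{M}-\log\int_De^{-u}\,dm\le\frac{\cE_D(v)}{M}+\log N(\nu,v)+C,
\eeq
where $C$ depends only on $\Om$ and $V$.
\end{theo}

\begin{proof}
Choose an integer $q$ such that $\psi=q\log(1+|z|^2)-\log V$ is pluri-subharmonic in $\Om$. Write $(1+|z|^2)^q=\sum_\alpha|s_\alpha|^2$, with finitely many monomials $s_\alpha$. Then $\sum_\alpha|s_\alpha|^2e^{-\psi}=V$. Let $u_t$ be the geodesic from $u$ to $v$, and let $Z=\int_De^{-u}dm$. Define
$$\xi_\alpha(f)=\int_D\frac{f\,\overline{s_\alpha}}{(1+|z|^2)^q}\,d\nu=\frac1Z\langle f,s_\alpha\rangle_0,\qquad \kappa(t)=\sum_\alpha\|\xi_\alpha\|_t^2 .$$
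As a sum of log-convex functions, $\kappa$ is log-convex, and it is continuous on $[0,1]$. At the end points,
$$\kappa(0)=\frac1{Z^2}\sum_\alpha\|s_\alpha\|_0^2=\frac1Z,\qquad \kappa(1)\le C\,N(\nu,v).$$

Since $\sum_\alpha\xi_\alpha(s_\alpha)=1$, the Cauchy-Schwarz inequality gives
$$1\le\kappa(t)\sum_\alpha\|s_\alpha\|_t^2=\kappa(t)\int_De^{-u_t}dm=\frac{\kappa(t)}{\kappa(0)}\int_De^{u-u_t}\,d\nu .$$
By convexity and the bound $|u_t-u|\le Ct$, it follows that
$$\log\frac{\kappa(1)}{\kappa(0)}\ge\frac1t\log\frac{\kappa(t)}{\kappa(0)}\ge\frac1t\int_D(u_t-u)\,d\nu-O(t).$$
On the other hand, \eqref{convex} and \eqref{affine} give
$$M\int_D(u_t-u)\,d\nu\ge\cE_D(u)-\cE_D(u_t)=t\big(\cE_D(u)-\cE_D(v)\big).$$
Letting $t\to0$, we obtain \eqref{rev}.
\end{proof}

\section{Brezis-Merle type alternative}

In this section we prove Theorem \ref{blow}. Denote $\mu_j=(dd^cu_j)^n$, $Z_j=Z(u_j)\ge1$ and $\lambda_j=\La^{(j)}/Z_j$. Then $\mu_j=\lambda_je^{-u_j}dm$, and $\lambda_j$ is bounded. We pass to a subsequence such that $\mu_j\rightharpoonup\mu$ on $\bom$, and such that the conclusions of Lemma \ref{limit} hold both for $u_j$ in $\Om$ and for $w_j=\tilde\varphi_{\mu_j}$ in $B$. Let $u\in\mathcal F(\Om)$ be the limit of $u_j$, and let
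$$S=\{a\in\bom\ |\ \mu(\{a\})\ge(n/3)^n\}.$$
This is a finite set. The proof has five steps.

\vskip 8pt
\noindent{\it Step 1:} We show that $u_j$ is locally uniformly bounded on $\bom\setminus S$. The idea of comparing with the logarithm of a holomorphic function is taken from the relative estimates of Di Nezza and Lu \cite{DL}.

Let $x\in\bom\setminus S$. By Lemma \ref{limit}, $\int_Ue^{-3w_j}dx\le C$ for a neighborhood $U\Subset B$ of $x$. Choose $\chi\in C_0^\infty(U)$ equal to $1$ near $x$. Solve $\bar\p g_j=\bar\p\chi$ in $B$ by H\"ormander's estimate, with the weight $3w_j+n\log|z-x|^2+|z|^2$. Then $g_j(x)=0$, so $f_j=\chi-g_j$ is holomorphic in $B$ and
$$f_j(x)=1,\qquad\int_B|f_j|^2e^{-3w_j}dx\le C .$$
Since $w_j\le0$, the functions $f_j$ are uniformly bounded and equicontinuous on $\bom$. Dividing by a constant, we may assume that $|f_j|\le1$ on $\bom$, and that $|f_j|\ge c>0$ on a fixed neighborhood of $x$.

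Consider the open set $\Om_j=\{z\in\Om\ |\ u_j<\log|f_j|^2\}$. Since $w_j\le u_j$,
$$\int_{\Om_j}e^{-2u_j}dx\le\int_\Om|f_j|^2e^{-3u_j}dx\le C .$$
So the density of $1_{\Om_j}\mu_j$ is bounded in $L^2$, and its potential $\psi_j\in\PSH_0(\Om)$ satisfies $\psi_j\ge-C$. In $\Om_j$ the function $\log|f_j|^2$ is bounded and pluri-harmonic. Thus $\psi_j+\log|f_j|^2$ and $u_j$ have the same Monge-Amp\`ere measure in $\Om_j$, and $\psi_j+\log|f_j|^2\le u_j$ on $\p\Om_j$. By the comparison principle this inequality holds in $\Om_j$, and it is obvious outside $\Om_j$. Hence $u_j\ge-C$ near $x$.

If $S$ is empty, then $u_j$ is uniformly bounded, so $\lambda_je^{-u_j}$ converges in $L^2$. By \eqref{stab} we are in case (i). From now on we assume that $S\ne\emptyset$.

\vskip 8pt
\noindent{\it Step 2:} We show that $S\cap\pom=\emptyset$. We use a Pohozaev identity, as in \cite{MW} for the Laplacian and \cite{Li} for the Monge-Amp\`ere operator.

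By Lemma \ref{smooth} we can write $u_j=h_j\rho$, with $h_j\ge0$ smooth on $\bom$. On $\pom$ we have
$$d^cu_j\wedge(dd^cu_j)^{n-1}=h_j^n\,d\sigma,\qquad\text{where } d\sigma=d^c\rho\wedge(dd^c\rho)^{n-1}$$
is a smooth positive measure. For $w\in C^\infty(\bom)$, Stokes' theorem gives
\beq\label{green}
\int_\Om w\,d\mu_j=\int_\pom w\,h_j^n\,d\sigma+\int_\Om u_j\,dd^cw\wedge(dd^cu_j)^{n-1}.
\eeq

We claim that $h_j$ is locally uniformly bounded on $\pom\setminus S$. Let $y$ range over a compact subset of $\pom\setminus S$. By Step 1, there are $r,C>0$ such that $|u_j|$ and the density of $\mu_j$ are at most $C$ in $\Om\cap B_r(y)$. For a large constant $A$, the function $A\rho-Cr^{-2}|z-y|^2$ is pluri-subharmonic there, and its Monge-Amp\`ere measure dominates $\mu_j$. It lies below $u_j$ on the boundary of $\Om\cap B_r(y)$, and hence inside. Therefore $h_j(y)\le A$.

Let $Y$ be the real part of a polynomial holomorphic vector field, chosen so that $Y\rho>0$ at each of the finitely many points of $S\cap\pom$. The Lie derivative $L_Y$ commutes with $dd^c$. Since $u_j=0$ on $\pom$,
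$$0=\int_\Om L_Y\big(u_j(dd^cu_j)^n\big)=\int_\Om Yu_j\,d\mu_j+n\int_\Om u_j\,dd^c(Yu_j)\wedge(dd^cu_j)^{n-1}.$$
Using \eqref{green} with $w=Yu_j$, and then the equation, we get
$$\frac n{n+1}\int_\pom h_j^{n+1}\,Y\rho\,d\sigma=\int_\Om Yu_j\,d\mu_j=\lambda_j\int_\Om(e^{-u_j}-1)\operatorname{div}(VY)\,dx .$$
The right hand side is bounded. Now $Y\rho\ge c>0$ near $S\cap\pom$, and $h_j$ is bounded on the rest of $\pom$. Hence
\beq\label{hbound}
\int_\pom h_j^{n+1}\,d\sigma\le C .
\eeq

Let $y\in\pom$. By strict pseudo-convexity there is a function $g$, holomorphic near $\bom$, with $g(y)=1$ and $|g|<1$ on $\bom\setminus\{y\}$. For $w=|g|^{2l}$ the last term in \eqref{green} is non-positive. By \eqref{hbound} and H\"older's inequality,
$$\mu(\{y\})\le\int_{\bom}|g|^{2l}\,d\mu\le C\Big(\int_\pom|g|^{2l(n+1)}\,d\sigma\Big)^{\frac1{n+1}}\to0\quad\text{as }l\to\infty .$$
Thus $y\notin S$.

\vskip 8pt
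\noindent{\it Step 3:} We localize Theorem \ref{reverse} and show that $\mu$ is supported in $S$.

Choose $r>0$ such that the balls $\overline B_r(a)$, $a\in S$, are disjoint and contained in $\Om$. By Step 1 there is a constant $A$ such that $u_j>-A$ on their boundaries. Fix $a\in S$. We have $u(a)=-\infty$. Indeed, otherwise $c_a(u)=\infty$, so $e^{-u_j}$ would be bounded in $L^2$ near $a$, and $\mu$ would have no atom at $a$. By Hartogs' lemma, for each $A'$ there is a neighborhood of $a$ on which $u_j<-A'$ for all large $j$. In particular $u_j<-A$ on a fixed ball $B_{r'}(a)$.

Let $D_j=D_{a,j}$ be the component of $\{u_j<-A\}$ that contains $B_{r'}(a)$. It is a hyper-convex domain, and $D_j\Subset B_r(a)$. Denote
$$M_j=M_{a,j}=\mu_j(D_j),\qquad\nu_j=\frac{\mu_j|_{D_j}}{M_j},\qquad T_j=T_{a,j}=\int(-u_j)\,d\nu_j .$$
Then $\liminf M_j\ge\mu(\{a\})>0$, and $T_j\to\infty$ by the previous paragraph. By Step 1, for every $\delta>0$,
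\beq\label{tail}
\nu_j\le C_\delta Z_j^{-1}\,dx\quad\text{on }D_j\setminus B_\delta(a).
\eeq

The function $u_j+A$ satisfies the hypothesis of Theorem \ref{reverse} in $D_j$, with
$$\frac{\cE_{D_j}(u_j+A)}{M_j}=\frac{T_j-A}{n+1},\qquad\int_{D_j}e^{-u_j-A}\,dm=\frac{e^{-A}M_j}{\La^{(j)}}\,Z_j .$$
Therefore, for every $v\in\PSH_0(D_j)$,
\beq\label{local}
\frac{T_j}{n+1}-\log Z_j\le\frac{\cE_{D_j}(v)}{M_j}+\log N(\nu_j,v)+C,
\eeq
with $C$ independent of $j$ and $v$. The mean value inequality on $B_{r'/2}(a)$, together with \eqref{tail}, shows that $N(\nu_j,0)\le C$. Taking $v=0$, we obtain
\beq\label{TZ}
T_j\le(n+1)\log Z_j+C .
\eeq
Hence $Z_j\to\infty$. By Step 1, $\mu=\sum_{a\in S}M_a\delta_a$, and $M_{a,j}\to M_a$.

\vskip 8pt
\noindent{\it Step 4:} We show that $M_a\ge\La_n$, and identify $u$ in the case of equality.

Let $\frac n{n+1}<c<1$. By Jensen's inequality and \eqref{TZ},
$$\int_{D_j}e^{-cu_j}\,dm=\frac{M_jZ_j}{\La^{(j)}}\int e^{(1-c)u_j}\,d\nu_j\ge C^{-1}Z_j^{\,1-(1-c)(n+1)}\to\infty .$$
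By Step 1, the integral of $e^{-cu_j}$ over any neighborhood of $a$ then tends to infinity. So the Demailly-Koll\'ar theorem gives $c_a(u)\le\frac n{n+1}$. Write $e_i=e_i(u,a)$. By \eqref{DP} and Lemma \ref{limit},
\beq\label{chain}
\frac n{n+1}\ge\sum_{i=0}^{n-1}\frac{e_i}{e_{i+1}}\ge n\,e_n^{-1/n}\ge n\,M_a^{-1/n}.
\eeq
Hence $M_a\ge\La_n$, and we are in case (ii).

Suppose that $M_a=\La_n$ for all $a\in S$. This is automatic when $\La=\La_n$. We use the equality case of \eqref{DP}, as in Rashkovskii \cite{R1}. Equality holds throughout \eqref{chain}, so all the ratios $e_i/e_{i+1}$ are equal to $\frac1{n+1}$. Thus $e_1=n+1$ and $e_n=\La_n$ at each $a\in S$. The first identity gives $u\le(n+1)G_S$. The second, together with the bound on the total mass in Lemma \ref{limit}, gives
$$(dd^cu)^n=\La_n\sum_{a\in S}\delta_a=\big(dd^c(n+1)G_S\big)^n .$$
Two functions in $\mathcal F(\Om)$ that are ordered and have the same Monge-Amp\`ere measure coincide \cite[Theorem 3.6]{ACCP}. Hence $u=(n+1)G_S$.

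\vskip 8pt
\noindent{\it Step 5:} It remains to show that if $M_a>\La_n$ for some $a\in S$, then $J_{\La^{(j)}}(u_j)\to-\infty$.

Fix $\tau>0$. Let $G_j$ be the Green function of $D_j$ with pole $a$, and take
$$v_j=(n+1)\max(G_j,-\tau)$$
in \eqref{local}. The measure $(dd^cv_j)^n$ has mass $\La_n$ and is carried by $\{G_j=-\tau\}$, so $\cE_{D_j}(v_j)=\La_n\tau$. On $B_{r'}(a)$ we have $G_j\le\log(|z-a|^2/r'^2)$. Hence $v_j=-(n+1)\tau$ on $B_{2\delta}(a)$, where $2\delta=r'e^{-\tau/2}$.

Let $f$ be holomorphic in $D_j$ with $\int_{D_j}|f|^2e^{-v_j}dx\le1$. By the mean value inequality,
$$\sup_{B_\delta(a)}|f|^2\le C\delta^{-2n}e^{-(n+1)\tau}\le Ce^{-\tau},$$
with $C$ independent of $\tau$. By \eqref{tail}, $\int_{D_j\setminus B_\delta(a)}|f|\,d\nu_j\le C_\delta/Z_j\to0$. Therefore $\limsup_jN(\nu_j,v_j)\le Ce^{-\tau}$, and \eqref{local} gives
$$\limsup_{j\to\infty}\Big(\frac{T_{a,j}}{n+1}-\log Z_j\Big)\le\Big(\frac{\La_n}{M_a}-1\Big)\tau+C .$$
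Since $\tau$ is arbitrary and $M_a>\La_n$, the left hand side is $-\infty$.

Outside the sets $D_{b,j}$, $b\in S$, the functions $u_j$ are uniformly bounded and $\mu_j$ has mass $O(1/Z_j)$. Hence
$$J_{\La^{(j)}}(u_j)=\sum_{b\in S}\frac{M_{b,j}}{\La^{(j)}}\Big(\frac{T_{b,j}}{n+1}-\log Z_j\Big)+o(1).$$
Every term is bounded above by \eqref{TZ}, and the term with $b=a$ tends to $-\infty$. Theorem \ref{blow} is proved.
\hfill$\square$

\section{Proof of Theorem \ref{exist}}

In this section we construct solutions by a min-max argument. Its outline follows \cite{DJLW,DM}, including the use of barycenter spaces \cite{BC} and of Struwe's monotonicity trick \cite{St}. The min-max value provides the lower bound on $J_\La$ required in Theorem \ref{blow}. Since $\PSH_0(\Om)$ is not a linear space, we work with densities and the free energy, as in \cite{Be,BB}. In place of a gradient flow we use one step of the Ricci iteration \cite{Ru,GKY}.

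Let $\mathcal D$ be the convex set of continuous probability densities on $\bom$ with respect to $dm$, with the uniform norm. For $\beta>0$ and $f\in\mathcal D$, denote
$$\mathcal G_\beta(f)=\Ent(f)-n\beta\,\cE(\varphi_f),\qquad \mathcal T_\beta f=\frac{e^{-\beta\varphi_f}}{Z(\beta\varphi_f)},\qquad H_\beta(f)=\int f\log\frac f{\mathcal T_\beta f}\,dm\ge0 .$$
By \eqref{stab}, $\mathcal G_\beta$ and $\mathcal T_\beta$ are continuous on $\mathcal D$. If $\mathcal T_\beta f=f$, then $\beta\varphi_f$ solves \eqref{MF} with $\La=\beta^n$. From the definitions,
\beq\label{GJ}
\mathcal G_\beta(f)=H_\beta(f)+J_{\beta^n}(\beta\varphi_f).
\eeq

\begin{lem}\label{descent}
For $f\in\mathcal D$ and $0\le s\le1$,
$$\mathcal G_\beta\big((1-s)f+s\mathcal T_\beta f\big)\le\mathcal G_\beta(f)-sH_\beta(f).$$
\end{lem}

\begin{proof}
Let $g=(1-s)f+s\mathcal T_\beta f$. By \eqref{convex}, $n\cE(\varphi_g)\ge\int(-\varphi_f)g\,dm-\cE(\varphi_f)$. Hence
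$$\mathcal G_\beta(g)\le\int g\log\frac g{\mathcal T_\beta f}\,dm+J_{\beta^n}(\beta\varphi_f).$$
By convexity, the integral is at most $(1-s)H_\beta(f)$. Now use \eqref{GJ}.
\end{proof}

\begin{lem}\label{PS}
Suppose that $f_j\in\mathcal D$, $\cE(\varphi_{f_j})\le C$, $H_\beta(f_j)\to0$ and $\mathcal G_\beta(f_j)\to c$. Then \eqref{MF} with $\La=\beta^n$ has a solution $u$ with $J_\La(u)=c$.
\end{lem}

\begin{proof}
Write $\varphi_j=\varphi_{f_j}$. By \eqref{MT}, $\int e^{-p\varphi_j}dm\le C_p$ for every $p>0$. Along a subsequence, $\varphi_j$ converges in $L^1$ and almost everywhere to some $\varphi$. Then $\mathcal T_\beta f_j\to g=e^{-\beta\varphi}/Z(\beta\varphi)$ in $L^2$. By Pinsker's inequality, $\|f_j-\mathcal T_\beta f_j\|_{L^1}^2\le2H_\beta(f_j)\to0$. So $f_j\to g$ in $L^1$, and \eqref{stab} gives $\varphi=\varphi_g$. Thus $\varphi$ is continuous and $u=\beta\varphi$ is a solution.

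The entropies $\Ent(f_j)=\mathcal G_\beta(f_j)+n\beta\cE(\varphi_j)$ are bounded. By \eqref{jensen}, for every $p>0$,
$$\limsup_{j\to\infty}\int|\varphi_j-\varphi|f_j\,dm\le\frac1p\limsup_{j\to\infty}\Big(C+\log\int e^{p|\varphi_j-\varphi|}\,dm\Big)=\frac Cp .$$
Hence $\cE(\varphi_j)\to\cE(\varphi)$. By \eqref{GJ}, $J_\La(u)=\lim J_\La(\beta\varphi_j)=c$.
\end{proof}

Let $\mathcal P$ be the space of probability measures on $\bom$, with the Wasserstein distance, which induces the weak topology. Let $\mathcal B_k\subset\mathcal P$ be the set of measures supported in at most $k$ points. The following topological fact is essentially known.

\begin{lem}\label{top}
For $k\ge1$, $\mathcal B_k$ is a retract of a neighborhood in $\mathcal P$. If $H_d(\Om;\mathbb Z)\ne0$ for some $d\ge1$, then $\mathcal B_k$ is not contractible.
\end{lem}

\begin{proof}
Identify $\bom$ with a finite polyhedron in a Euclidean space. The moments of degree at most $2k$ map $\mathcal B_k$ homeomorphically onto a compact semi-algebraic set, which is triangulable. So $\mathcal B_k$ is an absolute neighborhood retract, and the first assertion follows.

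By the universal coefficient theorem, there are a prime $p$ and $d\ge1$ such that $H_d(\bom;\mathbb F_p)\ne0$ and either $p=2$ or $d$ is odd. Let $X$ be the suspension of $\bom$, and let $SP^kX$ be its $k$-th symmetric product. By Kallel and Karoui \cite[Theorem 1.1]{KK}, the suspension of $\mathcal B_k$ is homotopy equivalent to $SP^kX/SP^{k-1}X$. The $\mathbb F_p$-homology of $SP^kX$ depends only on that of $X$ \cite{Dol}, and the inclusion $SP^{k-1}X\subset SP^kX$ is injective in homology \cite{Ste}. So in computing the $\mathbb F_p$-homology of the quotient we may replace $X$ by a wedge of spheres, one of which is $S^{d+1}$. The quotient then retracts onto $SP^kS^{d+1}/SP^{k-1}S^{d+1}$. Now $SP^kS^{d+1}$ is a closed pseudo-manifold, and it is orientable when $d$ is odd. Its fundamental class with $\mathbb F_p$ coefficients survives in the quotient, because $SP^{k-1}S^{d+1}$ has lower dimension.
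\end{proof}

\noindent{\it Proof of Theorem \ref{exist}.}
First let $\La=\beta^n<\La_n$, which is the case treated in \cite{BB}. By \eqref{MT} and \eqref{GJ}, $\mathcal G_{\beta'}$ is bounded below for every $\beta'<n+1$. Taking $\beta'>\beta$, we see that a minimizing sequence $f_j$ for $\mathcal G_\beta$ has bounded energy. By Lemma \ref{descent}, $H_\beta(f_j)\to0$. So Lemma \ref{PS} gives a solution.

Now let $k\ge1$, and fix $\beta_1,\beta_2>0$ with
$$k\La_n<\beta_1^n<\La<\beta_2^n<(k+1)\La_n .$$
In the three steps below, $\beta$ ranges over $[\beta_1,\beta_2]$. Let $R:\mathcal U\to\mathcal B_k$ be a retraction from a neighborhood $\mathcal U$ of $\mathcal B_k$. We identify a density $f$ with the measure $f\,dm$.

\vskip 8pt
\noindent{\it Step 1:} We show that there is a constant $K$, independent of $\beta$, such that
\beq\label{low}
\mathcal G_\beta(f)\le-K\quad\Longrightarrow\quad\mathcal T_\beta f\in\mathcal U .
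\eeq
Otherwise, by \eqref{GJ} and the monotonicity of $J_\La$ in $\La$, there are $v_j\in\PSH_0(\Om)$ with $J_{\beta_2^n}(v_j)\to-\infty$ such that $e^{-v_j}dm/Z(v_j)$ converges to a measure outside $\mathcal B_k$. The support of this measure contains $k+1$ points. Apply Theorem \ref{improved} to small disjoint balls about these points, with $(k+1)b^n=\beta_2^n$. It gives $J_{\beta_2^n}(v_j)\ge-C$, a contradiction.

\vskip 8pt
\noindent{\it Step 2:} We construct a continuous map $\sigma\mapsto f_\sigma$ from $\mathcal B_k$ to $\mathcal D$ such that, for all $\beta$,
\beq\label{test}
\mathcal G_\beta(f_\sigma)\le-K-2,\quad\text{and}\quad\sigma\mapsto R(\mathcal T_\beta f_\sigma)\ \text{is homotopic to the identity}.
\eeq

Choose a continuous map $\pi:\bom\to\Om$ that is homotopic to the identity as a map into $\bom$. Let $\eta$ be a smooth radial probability density supported in the unit ball. For large $\tau$, set $\eps=e^{-\tau/2}$ and $\eta_\eps(z)=\eps^{-2n}\eta(z/\eps)$. For $\sigma\in\mathcal B_k$, write $\pi_*\sigma=\sum_{i=1}^k t_i\delta_{x_i}$ and define
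$$f_\sigma(z)=\frac1{V(z)}\sum_{i=1}^kt_i\,\eta_\eps(z-x_i).$$
This depends continuously on $\sigma$. Since $f_\sigma\le Ce^{n\tau}$, we have $\Ent(f_\sigma)\le n\tau+C$.

Let $\phi_i\in\PSH_0(\Om)$ be the potential of $\eta_\eps(z-x_i)\,dx$. On $\C^n$ this measure has a potential that is radial about $x_i$ and equals $\log|z-x_i|^2$ outside $B_\eps(x_i)$. The points $x_i$ lie in the compact set $\pi(\bom)\subset\Om$, so by the comparison principle the two potentials differ by $O(1)$ in $\Om$. Thus
$$\phi_i\le-\tau+C\ \ \text{in }B_\eps(x_i),\qquad\phi_i\ge\log|z-x_i|^2-C\ \ \text{in }\Om .$$
Again by the comparison principle,
$$\sum_lt_l^{1/n}\phi_l\le\varphi_{f_\sigma}\le t_i^{1/n}\phi_i\quad\text{for each }i .$$
The upper bound gives
$$(n+1)\cE(\varphi_{f_\sigma})\ge\sum_it_i^{1+1/n}(\tau-C)\ge k^{-1/n}(\tau-C).$$
Hence
$$\mathcal G_\beta(f_\sigma)\le n\tau\Big(1-\frac{\beta_1}{(n+1)k^{1/n}}\Big)+C .$$
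Since $\beta_1^n>k\La_n$, this tends to $-\infty$ as $\tau\to\infty$, uniformly in $\sigma$ and $\beta$.

By \eqref{GJ}, $\log Z(\beta\varphi_{f_\sigma})\ge-\mathcal G_\beta(f_\sigma)\to\infty$. The lower bound on $\varphi_{f_\sigma}$ then shows that, for any $r>0$, the mass of $\mathcal T_\beta f_\sigma$ outside $\bigcup_iB_r(x_i)$ tends to $0$ uniformly. So for large $\tau$, the segment joining $\pi_*\sigma$ to $\mathcal T_\beta f_\sigma$ lies in $\mathcal U$. Composing it with $R$ gives a homotopy between $\sigma\mapsto R(\mathcal T_\beta f_\sigma)$ and $\pi_*$, and $\pi_*$ is homotopic to the identity. Fixing such a $\tau$, we obtain \eqref{test}.

\vskip 8pt
\noindent{\it Step 3:} We solve the equation for almost every $\beta$, with a uniform lower bound on $J$.

Let $\mathcal C$ be the cone over $\mathcal B_k$. Let $\Gamma$ be the set of continuous maps $\gamma:\mathcal C\to\mathcal D$ that agree with $\sigma\mapsto f_\sigma$ on the base. It is nonempty because $\mathcal D$ is convex. Define
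$$c(\beta)=\inf_{\gamma\in\Gamma}\ \max_{\mathcal C}\ \mathcal G_\beta\circ\gamma .$$
If $\max\mathcal G_\beta\circ\gamma\le-K$ for some $\gamma\in\Gamma$, then by \eqref{low} and \eqref{test} the map $R\circ\mathcal T_\beta\circ\gamma$ would provide a contraction of $\mathcal B_k$. This contradicts Lemma \ref{top}. Hence $c(\beta)\ge-K$. Moreover $c$ is finite and non-increasing, so it is differentiable almost everywhere.

Let $\beta\in(\beta_1,\beta_2)$ be a point of differentiability, and let $\eps_j\downarrow0$. Choose $\gamma_j\in\Gamma$ with
$$\max_{\mathcal C}\mathcal G_{\beta-\eps_j}\circ\gamma_j\le c(\beta-\eps_j)+\eps_j\le c(\beta)+C\eps_j .$$
Let $\chi:\R\to[0,1]$ be continuous, with $\chi=0$ on $(-\infty,-K-2]$ and $\chi=1$ on $[-K-1,\infty)$. By \eqref{test}, the map
$$\tilde\gamma_j=\gamma_j+\chi(\mathcal G_\beta\circ\gamma_j)\,(\mathcal T_\beta\circ\gamma_j-\gamma_j)$$
also belongs to $\Gamma$. So there is $y_j\in\mathcal C$ with $\mathcal G_\beta(\tilde\gamma_j(y_j))\ge c(\beta)$. Let $f_j=\gamma_j(y_j)$. By Lemma \ref{descent}, $\mathcal G_\beta(f_j)\ge c(\beta)\ge-K$, so $\chi(\mathcal G_\beta(f_j))=1$. Using Lemma \ref{descent} once more, we get
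$$c(\beta)+H_\beta(f_j)\le\mathcal G_\beta(f_j)=\mathcal G_{\beta-\eps_j}(f_j)-n\eps_j\cE(\varphi_{f_j})\le c(\beta)+C\eps_j-n\eps_j\cE(\varphi_{f_j}).$$
Therefore $\cE(\varphi_{f_j})\le C$, $H_\beta(f_j)\to0$ and $\mathcal G_\beta(f_j)\to c(\beta)$. By Lemma \ref{PS}, there is a solution $u_\beta$ with mass $\beta^n$ and
$$J_{\beta^n}(u_\beta)=c(\beta)\ge-K .$$

Finally, let $\beta\to\La^{1/n}$ through points of differentiability, and apply Theorem \ref{blow} to the solutions $u_\beta$. Since $J_{\beta^n}(u_\beta)\ge-K$, case (ii) would force $\La$ to be an integer multiple of $\La_n$. So case (i) holds, and the limit is a solution with mass $\La$. It is smooth by Lemma \ref{smooth}.
\hfill$\square$

\begin{rem}
Two questions are left open. First, for $n\ge2$ we do not know whether the identity $M_a=\La_n$ in Theorem \ref{blow} holds without the lower bound on $J$. By Step 5 of Section 3, any counterexample must have $J_{\La^{(j)}}(u_j)\to-\infty$. Second, Theorem \ref{exist} says nothing about $\La\in\La_n\mathbb N$. Already for $n=1$, solvability at the first of these values depends on the geometry of $\Om$ and not only on its topology \cite{BL}.
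\end{rem}

\end{document}
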